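# Non-equilibrium fluctuations of an anharmonic chain at the Euler scale

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu (2020) proved a non-equilibrium central limit theorem, under hyperbolic scaling, for a chain of $n$ oscillators with conservative noise whose anharmonicity vanishes faster than $n^{-1/5}$. The case of a fixed anharmonic potential was left open. We settle it. For a fixed, possibly non-convex, potential and a fixed noise strength, the fluctuations follow the linearized $p$-system as long as the hydrodynamic solution is smooth. The initial relative entropy only needs to be $o(\sqrt n)$, and this condition is optimal.

## 1. Introduction

### 1.1 The model

Let $\eta=(p_i,r_i)_{i\in\mathbb Z/n\mathbb Z}$ be the momenta and stretches. Write $\nabla f_i=f_{i+1}-f_i$ and $V'_i=V'(r_i)$. With independent Brownian motions $B_i$, the dynamics is
$$dp_i=n\nabla V'_i\,dt,\qquad dr_i=n\nabla p_{i-1}\,dt+\tfrac{n\gamma}2(\nabla V'_i-\nabla V'_{i-1})\,dt+\sqrt{n\gamma}\,(dB_{i-1}-dB_i).$$
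Its generator is $n(A+\gamma S)$, where
$$A=\sum_i(\nabla V'_i\,\partial_{p_i}+\nabla p_{i-1}\,\partial_{r_i}),\qquad S=-\tfrac12\sum_jY_j^*Y_j,$$
$$Y_j=\partial_{r_{j+1}}-\partial_{r_j},\qquad Y_j^*=\nabla V'_j-Y_j.$$
This is the model of [X] at temperature 1. Other temperatures reduce to this one by rescaling $p,r,V,\gamma$.

Let $\pi_\tau(dr)=e^{\tau r-V(r)-G(\tau)}dr$ be a probability measure. The equilibrium tension is $\boldsymbol\tau=(G')^{-1}$. The hydrodynamic equation on the unit torus $\mathbb T$ is
$$\partial_t\mathfrak p=\partial_x\boldsymbol\tau(\mathfrak r),\qquad \partial_t\mathfrak r=\partial_x\mathfrak p.\tag{1}$$

We allow $V$, $\gamma$ and $(\mathfrak p,\mathfrak r)$ to depend on $n\ge10$. We assume the following, with positive constants $C_\pm,\gamma_*,T$ independent of $n$.

- **(A1)** $V$ is smooth, $|V'(0)|+\sup|V''|\le C_+$, and $V'(r)-V'(r')\ge C_-(r-r')-C_+$ for $r\ge r'$.
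- **(A2)** $\gamma_*\le\gamma\le n$.
- **(A3)** $(\mathfrak p,\mathfrak r)$ solves (1) on $[0,T]\times\mathbb T$. It and each of its derivatives are bounded uniformly in $n$.

Every fixed smooth $V$ with $V''$ bounded and $\liminf_{|r|\to\infty}V''>0$ satisfies (A1). For fixed $V$ and smooth initial data, (A3) says that $T$ precedes the first shock. We measure anharmonicity by $\sigma=\sup V''-\inf V''$.

Put $c=\boldsymbol\tau'(\mathfrak r)$. Let $\mathfrak p_i,\mathfrak r_i,\tau_i,c_i$ be the values of $\mathfrak p,\mathfrak r,\boldsymbol\tau(\mathfrak r),c$ at $(t,i/n)$, and set
$$\hat p_i=p_i-\mathfrak p_i,\quad \hat r_i=r_i-\mathfrak r_i,\quad \xi_i=V'_i-\tau_i,\quad \Phi_i=\xi_i-c_i\hat r_i.$$
The local Gibbs measure is $\mu_t=\bigotimes_i\mathcal N(\mathfrak p_i,1)\otimes\pi_{\tau_i}$. Let $\mathbf P$ be the law of the process, and let $H_n(t)$ be the relative entropy of the law of $\eta(t)$ with respect to $\mu_t$. The fluctuation field is
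$$\mathcal X^n_t=n^{-1/2}\sum_i(\hat p_i,\hat r_i)\,\delta_{i/n}.$$
Let $\mathsf U_{t,s}$ be the propagator of the linearization of (1),
$$\partial_t\tilde p=\partial_x(c\,\tilde r),\qquad\partial_t\tilde r=\partial_x\tilde p.\tag{2}$$

### 1.2 Previous results

The best result I know for this problem is Xu's [X]. It treats $V=r^2/2+\sigma_nU$ with $|U''|\le1$, $\sigma_n\to0$ and $\gamma_n\ge1$. Xu proves
$$H_n(t)\le C\big(H_n(0)+\gamma_n+\sigma_n^{6/5}\gamma_n^{-1/5}n^{4/5}\big).$$
Xu also proves that $\mathcal X^n$ converges in $C([0,T];H^{-\kappa})$, $\kappa>9/2$, to the solution of (2) with $c\equiv1$. This requires $H_n(0)=O(1)$ and fast decay of $\sigma_n$. For $\sigma_n=n^{-a}$ it requires $a>1/4$ if $\gamma_n=1$, and $a>1/5$ with a suitably diverging $\gamma_n$. Fixed anharmonicity is stated there as an open problem.

For noisy anharmonic dynamics, the law of large numbers is known [OVY, BO], and so are equilibrium fluctuations at the Euler scale [OX]. Hayashi and Olla [HO] reach longer times, in equilibrium and with vanishing anharmonicity. The non-equilibrium results [CY, JM, LS] concern diffusive scaling. Under hyperbolic scaling, non-equilibrium fluctuations are known for special solvable models such as TASEP [R].

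### 1.3 New results

**Theorem 1.** Assume (A1)–(A3), $\gamma=o(\sqrt n)$ and $H_n(0)=o(\sqrt n)$. Then:

(a) $\sup_{t\le T}H_n(t)=o(\sqrt n)$.

(b) Uniformly over $g$ in bounded subsets of $C^1([0,T]\times\mathbb T)$,
$$\mathbf E_{\mathbf P}\sup_{t\le T}\Big|\int_0^t\sum_i g(s,i/n)\Phi_i\,ds\Big|=o(\sqrt n).$$

(c) For every $\kappa>4$,
$$\mathbf E_{\mathbf P}\sup_{t\le T}\|\mathcal X^n_t-\mathsf U_{t,0}\mathcal X^n_0\|_{H^{-\kappa}}\to0.$$
If moreover $c$ converges uniformly and $\mathcal X^n_0$ converges in law in $H^{-\kappa}$, then $\mathcal X^n$ converges in law in $C([0,T];H^{-\kappa})$ to the solution of (2) with the limiting coefficient and initial datum.

The main case is that of fixed $V$, fixed profile and $\gamma=1$, which is the open problem of [X]. If the chain starts from $\mu_0$, the limit is Gaussian. It is the evolution under (2) of white noise with covariance $\operatorname{diag}(1,1/c(0,x))$. For smooth profiles, Theorem 1 also contains Xu's theorem, with no condition on the rate at which $\sigma_n\to0$.

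**Theorem 2.** Under (A1)–(A3),
$$\sup_{t\le T}H_n(t)\le C\big(H_n(0)+\gamma+\sigma^{3/2}\sqrt{n/\gamma}\big).$$

Section 6 shows that $H_n(0)=o(\sqrt n)$ cannot be weakened to $O(\sqrt n)$ in Theorem 1(c).

### 1.4 Method

Theorem 2 uses a path-space form of Yau's relative entropy method [Y] and the forward–backward martingale decomposition of Lyons and Zheng [LZ]. It also uses the flow argument of Jara and Menezes [JM], which applies here once $\Phi_i$ is rewritten through Stein's equation.

For fixed $V$ and $\gamma$, this gives an error $O(\sqrt n)$, exactly the size of the fluctuations. That error comes from blocks of length comparable to $\sqrt n$.

To remove it we use the nonlinear Hamiltonian dynamics. We build a quadratic observable spread over $N$ dyadic scales. Its image under $A$ is the divergence of a vector field of size $N^{-1/2}$, while its projection on the conserved quantities does not depend on $N$. This construction is motivated by the fluctuation–dissipation equations of [LY] and the superdiffusivity bounds of [LQSY].

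Below, $C$ depends only on the constants in (A1)–(A3). For a vector $b=(b_j)$ we write $Y^*b=\sum_jY_j^*b_j$ and $|b|^2=\sum_j b_j^2$.

## 2. Integration by parts

We have $\pi_\tau(V')=\tau$. For independent $r,r'$ with law $\pi_\tau$, the mean of $(V'(r)-V'(r'))(r-r')$ is 2. Hence (A1) gives
$$C^{-1}\le G''\le C,\qquad \inf V''\le 1/G''\le\sup V'',\qquad |\tau-V'(G'(\tau))|\le C.$$
So the $\tau_i$ stay in a bounded set, to which we restrict $\tau$ from now on. The density of $\pi_\tau$ is then at most $Ce^{-r^2/C}$. Consequently all derivatives of $\boldsymbol\tau(\mathfrak r)$ and of $c=1/G''(\boldsymbol\tau(\mathfrak r))$ are bounded uniformly in $n$.

Write $\partial^*=V'-\tau-\partial_r$, and $\partial_j^*$ when it acts on $r_j$. If $F$ does not depend on $r_l$ and $l>j$, telescoping gives
$$\partial_j^*F=(V'_l-\tau)F-\sum_{k=j}^{l-1}Y_k^*F.\tag{3}$$

**Lemma 3.** Let $F:\mathbb R\to\mathbb R$ be continuous.

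(i) If $\pi_\tau(F)=0$ and $|F|\le1+|r|$, there is a $C^1$ function $a^F$ with $\partial^*a^F=F$ and $|a^F|\le C$.

(ii) If $|F(r)-F(r')|\le1+|r-r'|$, there is a $C^1$ function $\beta^F(r_0,r_1)$, independent of $\tau$, with $Y_0^*\beta^F=F(r_1)-F(r_0)$ and $|\beta^F|\le C$. For $F(r)=r$ its gradient is bounded.

*Proof.* Set
$$a^F(r)=\int_0^\infty F(r+v)\,e^{V(r)-V(r+v)+\tau v}\,dv,$$
$$\beta^F=\int_0^\infty[F(r_1+v)-F(r_0-v)]\,e^{V(r_0)+V(r_1)-V(r_0-v)-V(r_1+v)}\,dv.$$
Taking the argument of $F$ as the integration variable shows that these functions are $C^1$ and solve the stated equations.

Put $u=r$ in (i) and $u=r_1-r_0$ in (ii). For $u\ge0$, (A1) bounds the exponential by $e^{-(C_-u-C)v-C_-v^2/2}$, and
$$\sup_{u\ge0}\int_0^\infty(1+u+v)(1+v)\,e^{-(C_-u-C)v-C_-v^2/2}\,dv<\infty.$$
This proves the bounds for $u\ge0$. It includes the gradient bound, because the gradient of the exponent is $O(v)$. For $u<0$, both integrands have integral zero over $\mathbb R$, so we integrate over $v<0$ instead. ∎

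Write $\beta_j^F=\beta^F(r_j,r_{j+1})$, and $\beta_j$ when $F(r)=r$. Then
$$\nabla V'_j=Y_j^*1,\qquad\nabla r_j=Y_j^*\beta_j.\tag{4}$$

For fixed $\tau$, let $\hat r=r-G'(\tau)$, $c=1/G''(\tau)$ and $\Phi=V'-\tau-c\hat r$. Then $\pi_\tau(\Phi)=0$ and $|\Phi'|\le\sigma$. So $a=a^\Phi$ satisfies
$$|a|\le C\sigma,\qquad\pi_\tau(a)=\pi_\tau(\hat r\Phi)=0,\qquad\pi_\tau(\hat ra)=\tfrac12\pi_\tau(\hat r^2\Phi)=-\tfrac c2G'''(\tau).\tag{5}$$
We write $a_i$ for $a(r_i)$ with parameter $\tau_i$. All functions obtained below from Lemma 3 are jointly $C^1$ in their variables and in $\tau$, by differentiation under the integral.

## 3. Entropy on path space

Let $\nu=\bigotimes_i\mathcal N(0,1)\otimes\pi_0$. In $L^2(\nu)$, $A$ is antisymmetric and $S$ is symmetric. Let $\mathbf P_\nu$ be the stationary law on $[0,T]$. We use the standard fact that its time reversal is the stationary diffusion with generator $n(-A+\gamma S)$; see [HP]. The drift here is smooth and globally Lipschitz, and the noise is additive.

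We have $d\mu_t/d\nu=e^{\varphi_t}$, where
$$\varphi_t=\sum_i\big[\mathfrak p_ip_i-\tfrac12\mathfrak p_i^2+\tau_ir_i-G(\tau_i)+G(0)\big].$$
Define
$$\mathbf R_t=e^{\varphi_t(\eta(t))}\,\mathbf P_\nu,\qquad\Lambda_t=\varphi_0(\eta(0))-\varphi_t(\eta(t))=\log\frac{d\mathbf R_0}{d\mathbf R_t}.$$
Under $\mathbf R_t$, the configuration $\eta(t)$ has law $\mu_t$. Also $H(\mathbf P|\mathbf R_0)=H_n(0)$.

We will need to condition $\mathbf P$ on events. So let $\mathbf Q$ be any path law with $H(\mathbf Q|\mathbf R_0)<\infty$. Write $\mathbf E$ for its expectation, and set
$$\mathcal H(t)=\gamma+\sup_{s\le t}H(\mathbf Q|\mathbf R_s).$$
The entropy inequality with respect to $\mu_0$ gives $\mathbf E|\eta(0)|^2\le C(n+\mathcal H(0))$. Hence $H(\mathbf Q|\mathbf P_\nu)\le C(n+\mathcal H(0))$, and a second application gives
$$\sup_{t\le T}\mathbf E|\eta(t)|^2\le C(n+\mathcal H(0)).\tag{6}$$
In particular $\mathcal H(T)<\infty$. Moreover,
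$$H(\text{law of }\eta(t)\,|\,\mu_t)\le H(\mathbf Q|\mathbf R_t)=H(\mathbf Q|\mathbf R_0)+\mathbf E\Lambda_t.\tag{7}$$

**Lemma 4.** (i) If $\mathcal M$ is a continuous local martingale under $\mathbf R_s$, started at 0, with total quadratic variation $\langle\mathcal M\rangle$, then
$$\mathbf E\sup|\mathcal M|\le C\big(\mathcal H(s)\,\mathbf E\langle\mathcal M\rangle\big)^{1/2}.$$

(ii) For every $C^1$ vector field $b(s,\eta)$,
$$\mathbf E\sup_{u\le t}\Big|\int_0^uY^*b\,ds\Big|\le C\Big(\frac{\mathcal H(t)}{n\gamma}\,\mathbf E\int_0^t|b|^2ds\Big)^{1/2}.$$

*Proof.* (i) The variable $J=\sup_u(\lambda\mathcal M_u-\lambda^2\langle\mathcal M\rangle_u/2)$ satisfies $\mathbf R_s(J>z)\le e^{-z}$. The entropy inequality gives $\mathbf EJ\le2H(\mathbf Q|\mathbf R_s)+2\log2$. Use both signs of $\lambda$ and optimize.

(ii) Since $\sum_jY_j^*=0$, we may subtract the average of the $b_j$ and assume $\sum_jb_j=0$. Choose linear functions $z_k(r)$ with $Y_jz_k=\delta_{jk}-1/n$. Then $Sz_k=-\frac12\nabla V'_k$. Under $\mathbf P_\nu$, the Stratonovich integral, defined as the limit of symmetric Riemann sums, is therefore
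$$\sum_k\int_0^ub_k\circ dz_k=\mathcal M_u+\int_0^u\Big(n\sum_kb_kAz_k-\frac{n\gamma}2Y^*b\Big)ds,$$
where $\mathcal M$ is a local martingale with $\langle\mathcal M\rangle_u=n\gamma\int_0^u|b|^2ds$.

Apply the same formula to the path $\eta(t-\cdot)$. The Stratonovich integral and $A$ both change sign. Adding the two formulas gives
$$n\gamma\int_0^uY^*b\,ds=\mathcal M_u+\widehat{\mathcal M}_t-\widehat{\mathcal M}_{t-u}.$$
Here $\widehat{\mathcal M}$ is a local martingale of the reversed path, with the same total quadratic variation. The identity also holds $\mathbf Q$-almost surely.

The density of $\mathbf R_0$ depends only on the starting point of the forward path, so $\mathcal M$ is a local martingale under $\mathbf R_0$. Likewise $\widehat{\mathcal M}$ is a local martingale under $\mathbf R_t$. Now apply (i). ∎

Call a family $(Z_k)$ an **$L$-average** if $Z_k$ depends only on sites within distance $CL$ of $k$, and $\mu_t(e^{\lambda Z_k})\le e^{C\lambda^2/L}$ for all $\lambda$. The basic example is a sum of $O(L)$ independent, centred, uniformly sub-Gaussian variables with weights $O(1/L)$.

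**Lemma 5.** Fix $t$. If $F_k\ge0$ depends only on sites within distance $CL$ of $k$, then for $\lambda>0$,
$$\sum_k\mathbf EF_k(\eta(t))\le\frac1\lambda\Big(CL\,\mathcal H(t)+\sum_k\log\mu_t(e^{\lambda F_k})\Big).\tag{8}$$
For an $L$-average and $D\ge0$,
$$\sum_k\mathbf E\big(Z_k^2-D/L\big)_+\le C\mathcal H(t)+C\frac nLe^{-D/C}.\tag{9}$$

*Proof.* Split the indices into $O(L)$ classes, in each of which the $F_k$ are independent under $\mu_t$. The entropy inequality, Hölder's inequality and (7) give (8).

For (9), choose a constant $\lambda>0$ with $\mu_t(e^{\lambda LZ_k^2})\le2$. Apply (8) to $F_k=(LZ_k^2-D)_+$ and use $e^{x_+}\le1+e^x$. ∎

## 4. Proof of Theorem 2

For $g\in C^1$, write $g_i=g(s,i/n)$ and
$$\mathcal B_t(g)=\mathbf E\sup_{u\le t}\Big|\int_0^u\sum_ig_i\Phi_i\,ds\Big|.$$

**Proposition 6.** For every $\mathbf Q$ as above,
$$\mathcal H(T)+\mathbf E\sup_{t\le T}|\Lambda_t|+\sup_{\|g\|_\infty\le1}\mathcal B_T(g)\le C\big(\mathcal H(0)+\sigma^{3/2}\sqrt{n/\gamma}\big).$$

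Taking $\mathbf Q=\mathbf P$ and using (7) gives Theorem 2.

*Proof.* Direct computation gives
$$\partial_t\varphi_t=\sum_i(\dot{\mathfrak p}_i\hat p_i+c_i\dot{\mathfrak r}_i\hat r_i),\qquad A\varphi_t=-\sum_i(\nabla\tau_i\,\hat p_i+\nabla\mathfrak p_{i-1}\,\xi_i),$$
and $S\varphi_t=\frac12\sum_i(\nabla\tau_i-\nabla\tau_{i-1})V'_i$. By (1),
$$(\partial_t+nA+n\gamma S)\varphi_t=-\sum_i\dot{\mathfrak r}_i\Phi_i+O(\gamma/n)\,(n+|\eta|^2).$$
The martingale part of $\varphi_t(\eta(t))$ has quadratic variation $O(\gamma)$. So (6), (7) and Lemma 4(i) give
$$\mathcal H(t)+\mathbf E\sup_{s\le t}|\Lambda_s|\le C\mathcal H(0)+2\mathcal B_t(\partial_t\mathfrak r).\tag{10}$$
If $\sigma=0$, then $\Phi_i=0$ and we are done. Assume $\sigma>0$ and $\|g\|_\infty\le1$.

Let $\theta_L(j)=(1-|j|/L)_+$. For an integer $1\le L\le n/10$, let
$$q_L(j)=L^{-1}\theta_L(j-2L).$$
This is a probability kernel supported in $(L,3L)$, with $q_L\le L^{-1}$ and $|\nabla q_L|\le L^{-2}$.

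By (3), for $0<d<n$,
$$\Phi_i=a_i\xi_{i+d}-\sum_{k=i}^{i+d-1}(Y_k^*-\nabla\tau_k)a_i.$$
Average over $d$ with the weights $q_L*q_L$. This gives
$$\sum_ig_i\Phi_i=\mathcal Q_L-Y^*b+\sum_k\nabla\tau_k\,b_k,$$
where
$$\mathcal Q_L=\sum_k\Big(\sum_jq_L(j)g_{k-j}a_{k-j}\Big)\Big(\sum_jq_L(j)\xi_{k+j}\Big),$$
$$b_k=\sum_{j\ge0}g_{k-j}a_{k-j}\sum_{d>j}(q_L*q_L)(d).$$

By (5), $b_k/(\sigma L)$ is an $L$-average. So are the two factors in $\mathcal Q_L$, after dividing the first by $\sigma$. Put $J_L(t)=\int_0^t(\mathcal H(s)+n/L)\,ds$. We use (9) with $D=0$, Lemma 4(ii), and the bounds $|\sum_k\nabla\tau_kb_k|\le Cn^{-1/2}|b|$ and $\mathcal H\ge\gamma$. They yield
$$\mathbf E\int_0^t|\mathcal Q_L|\,ds\le C\sigma J_L(t),\tag{11}$$
$$\mathbf E\sup_{u\le t}\Big|\int_0^u\Big(\sum_ig_i\Phi_i-\mathcal Q_L\Big)ds\Big|\le\frac{C\sigma L}{\sqrt{n\gamma}}\sqrt{\mathcal H(t)J_L(t)}.\tag{12}$$

Take $L=\min(\lceil\sqrt{n\gamma/\sigma}\,\rceil,\lfloor n/10\rfloor)$. Then
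$$\mathcal B_t(g)\le C\sqrt{\mathcal H(t)\,\sigma J_L(t)}+C\sigma J_L(t),$$
$$\sigma J_L(t)\le C\int_0^t\mathcal H\,ds+C\big(1+\sigma^{3/2}\sqrt{n/\gamma}\big).$$
Insert this in (10), absorb $\sqrt{\mathcal H(t)}$ by Young's inequality, and apply Gronwall's lemma. ∎

## 5. Proof of Theorem 1(a) and (b)

By (7) and (10), (b) implies (a). If $\gamma\to\infty$, (b) follows from Proposition 6. Passing to subsequences, we may therefore assume that **$\gamma$ is bounded**. We allow $g$ to depend on $n$, with $\|g\|_{C^1}\le1$; this gives the uniformity in (b).

### 5.1 A good event

Let $\Omega_n$ be the event that
$$\sum_{|j-k|\le n^{0.55}}|\eta_j(t)|^2\le n^{0.6}\quad\text{for all }k\text{ and all }t\le T.$$
We claim that $\mathbf P(\Omega_n)\to1$.

Let $f=d\mathbf P/d\mathbf R_0$, so that $d\mathbf P/d\mathbf R_t=fe^{\Lambda_t}$. We have $\mathbf E_{\mathbf P}\log^+f\le H_n(0)+1/e$. Together with Proposition 6, this shows that
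$$\Omega'=\{\log f+\sup_t\Lambda_t\le n^{0.55}\}$$
has probability tending to 1. For fixed $t$ and $k$, the Gaussian tails of $\mu_t$ give
$$\mathbf P\Big(\Omega',\ \sum_{|j-k|\le n^{0.55}}|\eta_j(t)|^2>n^{0.6}/4\Big)\le e^{Cn^{0.55}-n^{0.6}/C}.$$
A union bound covers all $k$ and all $t\in n^{-4}\mathbb Z\cap[0,T]$.

By (6), the drift of $\eta$ has expected squared $L^2(0,T)$ norm $O(n^3)$. By Cauchy–Schwarz, its integrals over intervals of length at most $n^{-4}$ tend to zero uniformly, in probability. With probability tending to 1, every $B_i$ oscillates by at most $n^{-3/2}$ on every grid interval. So $\eta$ moves by $o(1)$ between grid times, and the claim follows.

Every event $\Omega$ of positive probability satisfies
$$\mathbf P(\Omega)\,H\big(\mathbf P(\cdot|\Omega)\,\big|\,\mathbf R_0\big)\le H_n(0)+1.$$
Apply Proposition 6 to $\mathbf P(\cdot|\Omega_n^c)$. The contribution of $\Omega_n^c$ to the expectation in (b) is at most
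$$C\big(H_n(0)+1+\mathbf P(\Omega_n^c)\sqrt n\big)=o(\sqrt n).$$

It remains to prove $\mathcal B_T(g)=o(\sqrt n)$ for $\mathbf Q=\mathbf P(\cdot|\Omega_n)$. We use this $\mathbf Q$ for the rest of the section. By Proposition 6,
$$\bar{\mathcal H}(t):=\limsup_n n^{-1/2}\mathcal H(t)\le C,\qquad\bar{\mathcal H}(0)=0.$$

### 5.2 Fields at scale $\sqrt n$

Put $\ell=\sqrt n$. Fix $R,K\ge1$ and an integer $N\ge2$. We always let $n\to\infty$ first. The constants $C$ do not depend on $R,K,N$, and the constants $C_R$ do not depend on $K,N$. The symbols $O(\cdot)$ and $o(\cdot)$ may depend on all three.

Let $\ell_1=\lceil\ell/R\rceil$, $\ell_2=\lceil R\ell\rceil$ and $q^\pm=q_{\ell_1}\pm q_{\ell_2}$. Let $\phi(j)=\sum_{d>j}q^-(d)$. Then $|\phi|\le1$, and $\phi$ is supported in $(\ell_1,3\ell_2)$. Define
$$\langle z\rangle_k=\sqrt\ell\sum_iq^+(k-i)z_i,\qquad\Xi_k=\sqrt\ell\sum_jq^-(j)\xi_{k+j},\qquad P_k=\frac1{\sqrt\ell}\sum_j\phi(j)\hat p_{k+j}.$$
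If each $z_i$ depends on sites within a fixed distance of $i$, then for large $n$ the field $\langle z\rangle_k$ depends only on sites in
$$I_k=[k-4\ell_2,\ k-\ell_1/2].$$
The fields $\Xi_k$ and $P_k$ depend only on sites to the right of $k$.

Let $\mathcal A=A+n^{-1}\partial_t$, which is a derivation. By (1), $\mathcal A\hat p_i=\nabla\xi_i+O(n^{-2})$. Hence
$$\ell\mathcal AP_k=\Xi_k+O(\ell^{-5/2}).\tag{13}$$

For an array $F=(F_k(s,\eta))$, set
$$\|F\|^2=\int_0^T\frac1n\sum_k\mathbf E|F_k|^2ds,\qquad[F]_t=\limsup_n\mathbf E\sup_{u\le t}\Big|\int_0^u\frac1n\sum_kg_kF_k\,ds\Big|.$$
By (9), $\|\Xi\|+\|P\|\le C_R$ for large $n$.

We have $q^+*q^-=q_{\ell_1}*q_{\ell_1}-q_{\ell_2}*q_{\ell_2}$. Since $a$ is bounded and $g$ is Lipschitz,
$$n^{-1/2}(\mathcal Q_{\ell_1}-\mathcal Q_{\ell_2})=\frac1n\sum_k\big(g_k\langle a\rangle_k+O(\ell^{-1/2})\big)\Xi_k.$$
Apply (12) with $L=\ell_1$ and (11) with $L=\ell_2$. We obtain
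$$\limsup_nn^{-1/2}\mathcal B_t(g)\le CR^{-1/2}+C\int_0^t\bar{\mathcal H}\,ds+[\langle a\rangle\Xi]_t.\tag{14}$$
The rest of the section bounds the last term, using two rules.

**Lemma 7.** (i) Let $b_k=(b_{k,j})_j$ be $C^1$ vector fields with $b_{k,j}=0$ for $|j-k|>5\ell_2$. Then $[\ell\,Y^*b]_T\le C_R\limsup\|b\|$.

(ii) Let $F_k$ be smooth and depend only on sites within $4\ell_2$ of $k$. Suppose $\sup_{k,t}|F_k|=o(\ell)$ uniformly on $\Omega_n$. Then $[\ell\mathcal AF]_T\le C_R\limsup\|YF\|$, where $YF_k=(Y_jF_k)_j$.

*Proof.* By Cauchy–Schwarz,
$$\Big|\frac\ell n\sum_kg_kb_k\Big|^2\le CR\,\ell\cdot\frac1n\sum_k|b_k|^2.\tag{15}$$
Since $\mathcal H(T)/n\le C/\ell$, Lemma 4(ii) gives (i).

For (ii), apply Itô's formula to $\ell n^{-2}\sum_kg_kF_k$. Its drift is
$$\frac1n\sum_kg_k\,\ell(\mathcal A+\gamma S)F_k+o(1),$$
and its boundary values are $o(1)$. The term containing $SF_k=-\frac12Y^*YF_k$ is handled by (i). By (15), the martingale has expected quadratic variation at most $C_R\ell^{-1}\|YF\|^2$. Lemma 4(i) completes the proof. ∎

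Let $m_j=1+\sum_{|i-j|\le2^{N+3}}|\eta_i|$. On $\Omega_n$,
$$\sum_{|j-k|\le5\ell_2}m_j^2=O(\ell^{1.2}).\tag{16}$$
Suppose $0\le z_j\le O(1)m_j^2$, and $z_j$ depends only on sites within a fixed distance of $j$. Then (8) with $\lambda=n^{-1/4}$ gives, uniformly in $t$,
$$\frac1n\sum_j\mathbf Ez_j\le\max_j\mu_t(z_j)+o(1).\tag{17}$$

### 5.3 An almost conserved quadratic observable

Set
$$\psi_m=2\theta_m-\theta_{2m},\qquad\psi=\frac1N\sum_{s=1}^N\psi_{2^s}.$$
The function $\psi_m$ vanishes for $|j|\ge2m$, and $|\nabla\psi_m|\le2/m$. The kernel $\psi$ is even and satisfies
$$\psi(0)=1,\qquad\sum_{d\ge1}\psi(d)=-\tfrac12,\qquad\sum_j|\nabla\psi(j)|^2\le C/N^2.\tag{18}$$
Define
$$w_i=-\frac12\sum_{d\ge1}\psi(d)\big[(p_{i+d}-p_i)^2+c_i(r_{i+d}-r_i)^2\big],\qquad W_k=\langle w-1\rangle_k.$$

The next lemma is the source of the gain over Proposition 6.

**Lemma 8.** Fix $\tau$ and let $c=1/G''(\tau)$. There are $C^1$ functions $b_j$, $|j|\le3\cdot2^N$, of the variables $(r_i)_{|i|\le3\cdot2^N}$, with at most linear growth, such that
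$$\sum_j\psi(j)(\nabla V'_j-c\nabla r_j)=\sum_jY_j^*b_j,\qquad\sum_j\pi_\tau^{\otimes}(b_j^2)\le C/N.$$

*Proof.* Consider one scale $m$. Put
$$\epsilon_j=\psi_m(j-1)-\psi_m(j),\qquad\bar\xi=\frac1m\sum_{2m<l\le3m}(V'_l-\tau).$$
With $\psi_m$ in place of $\psi$, the left side equals $\sum_j\epsilon_j\Phi(r_j)=\sum_j\epsilon_j\partial_j^*a(r_j)$.

Apply (3) and average over $l\in(2m,3m]$. If $\omega_k$ is the fraction of these $l$ that exceed $k$, the sum becomes
$$\bar\xi\sum_j\epsilon_ja(r_j)-\sum_kY_k^*\Big(\omega_k\sum_{j\le k}\epsilon_ja(r_j)\Big).$$
By Lemma 3(ii), $\sum_j\epsilon_ja(r_j)=\sum_k\psi_m(k)Y_k^*\beta_k^a$. The operators in this sum commute with $\bar\xi$. So at scale $m$ we can take
$$b_k^{(m)}=\psi_m(k)\,\bar\xi\,\beta_k^a-\omega_k\sum_{j\le k}\epsilon_ja(r_j).$$
The factors $\psi_m$, $\beta^a_k$ and $\omega_k$ are bounded. By independence and (5),
$$\|b_k^{(m)}\|_{L^2(\pi_\tau^\otimes)}\le Cm^{-1/2}\,1_{|k|\le3m}.$$

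Let $b_k=N^{-1}\sum_{s\le N}b_k^{(2^s)}$. Summing a geometric series gives $\|b_k\|_{L^2}\le CN^{-1}(1+|k|)^{-1/2}$. Square this and sum over $|k|\le3\cdot2^N$. ∎

Fix a smooth odd function $\chi_1$ with $\chi_1(z)=z$ on $[-1,1]$, $0\le\chi_1'\le1$, and $\chi_1'=0$ outside $[-2,2]$. Let $\chi_K(z)=K\chi_1(z/K)$.

**Lemma 9.** $[\chi_K'(P)\,\Xi\,W]_T\le C_RKN^{-1/2}$.

*Proof.* Fix $k$ and put $h_i=q^+(k-i)$. Then $h_i=O(\ell^{-1})$, while $\nabla h_i$ and $\nabla(h_ic_i)$ are $O(\ell^{-2})$.

Write $\simeq$ for equality up to $Y^*b$ with $b_j=O(\ell^{-2})m_j1_{j\in I_k}$. Functions of $p$ commute with $Y_j^*$. So by (4) we may drop terms of the form $O(\ell^{-2})f\,\nabla V'_j$ and $O(\ell^{-2})f\,\nabla r_j$, where $f$ is 1 or a momentum near $j$.

With $\delta f_i=f_{i+d}-f_i$ and $\Delta_df_i=2f_i-f_{i+d}-f_{i-d}$,
$$\begin{aligned}\tfrac12A\sum_ih_i\big[(\delta p_i)^2+c_i(\delta r_i)^2\big]&=\sum_ih_i\big[\delta p_i\,\delta\nabla V'_i+c_i\,\delta r_i\,(\delta p_i-\delta p_{i-1})\big]\\&\simeq\sum_ih_i\,\delta\hat p_i\,\big[\delta\nabla V'_i-c_i\,\delta\nabla r_i\big]\\&\simeq\sum_ih_i\,\hat p_i\,\big[\Delta_d\nabla V'_i-c_i\,\Delta_d\nabla r_i\big].\end{aligned}$$
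Both steps are summations by parts. The first also uses that $\delta r_{i+1}$ is a sum of $d$ gradients and that $\delta p_i-\delta\hat p_i=O(1/n)$. Multiply by $-\psi(d)$ and sum over $d\ge1$. By (18),
$$\sum_ih_iAw_i\simeq\sum_ih_i\hat p_i\Psi_i,\qquad\Psi_i=\sum_j\psi(j-i)(\nabla V'_j-c_i\nabla r_j).$$

We have two ways to write $\Psi_i$ as a divergence. Lemma 8, translated by $i$ and with $\tau=\tau_i$, gives $\Psi_i=\sum_jY_j^*b_{ij}$. Formula (4) gives $\Psi_i=\sum_jY_j^*b^0_{ij}$ with the bounded field $b_{ij}^0=\psi(j-i)(1-c_i\beta_j)$. To keep linear growth, we use the second for large momenta:
$$e_{ij}=\chi_M(\hat p_i)\,b_{ij}+\big(\hat p_i-\chi_M(\hat p_i)\big)\,b^0_{ij},\qquad e_j=\sum_ie_{ij}.$$
Here $M$ will depend only on $N$. Then $\hat p_i\Psi_i=\sum_jY_j^*e_{ij}$ and $e_{ij}=O(m_j)$. Therefore
$$AW_k=Y^*\mathbf b_k,\qquad\mathbf b_{k,j}=\sqrt\ell\,q^+(k-j)\,e_j+O(\ell^{-3/2})\,m_j1_{j\in I_k}.$$

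Under $\mu_t$, the $\hat p_i$ are independent, symmetric, and independent of $r$. So the $e_{ij}$ with different $i$ are orthogonal. On a fixed number of sites around $i$, the density of $\mu_t$ with respect to the product measure with tension $\tau_i$ tends to 1 in $L^2$, uniformly. Choose $M=M(N)$ large. Lemma 8 then gives
$$\mu_t(e_j^2)=\sum_i\mu_t(e_{ij}^2)\le C/N+o(1),$$
where we use the bound on each $\|b_k\|_{L^2}$ from its proof, which is uniform in $\tau$. Since $\ell\sum_jq^+(j)^2\le CR$, (17) gives
$$\limsup\|\mathbf b\|^2\le CR/N.$$

Similarly,
$$Y_jW_k=\sqrt\ell\,q^+(k-j)\,c_j\sum_d\psi(d)\nabla r_{j+d}+O(\ell^{-3/2})\,m_j1_{j\in I_k}.$$
Under $\mu_t$, the sum over $d$ has mean $O(1/n)$, and by (18) its variance is at most $C/N^2$. So $\limsup\|YW\|^2\le CR/N^2$.

By (16), $W_k$ and $\partial_tW_k$ are $O(\ell^{0.7})$ on $\Omega_n$. Hence (13) gives, on $\Omega_n$,
$$\ell\mathcal A\big(\chi_K(P_k)W_k\big)=\chi_K'(P_k)\,\Xi_kW_k+\ell\,Y^*\big(\chi_K(P_k)\mathbf b_k\big)+O(\ell^{-0.3}).$$
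Apply both parts of Lemma 7, using $|\chi_K|\le2K$ and $Y_jP_k=0$. ∎

### 5.4 Replacing $W$ by $-\langle a\rangle$

Fix $\tau$ and consider the bounded function
$$\zeta=a(r_0)+\tfrac12\big(c\,\beta(r_0,r_1)-1\big).$$
By (4), $\pi_\tau^\otimes(\beta)=\frac12\pi_\tau^\otimes((r_1-r_0)^2)=G''(\tau)$. Differentiating in $\tau$ gives $\pi_\tau^\otimes(\beta\,(\hat r_0+\hat r_1))=G'''(\tau)$. Together with (5), this yields the cancellation
$$\pi_\tau^\otimes(\zeta)=0,\qquad\pi_\tau^\otimes\big(\zeta\,(\hat r_0+\hat r_1)\big)=0.\tag{19}$$

Let $\zeta^0(r_0)=\int\zeta\,\pi_\tau(dr_1)$. Apply Lemma 3(i) to $\zeta^0$ in $r_0$, and to $\zeta-\zeta^0$ in $r_1$. We get
$$\zeta=\partial_0^*\alpha^0+\partial_1^*\alpha^1$$
with $\alpha^0,\alpha^1$ bounded and $C^1$. By (19), $\alpha=\alpha^0+\alpha^1$ has mean zero. Let $\zeta_i,\alpha_i$ be the translates with parameter $\tau_i$, and put
$$v_i=\frac{\alpha_i}N\sum_{d=2}^{N+1}\xi_{i+d},\qquad Z_k=\langle v\rangle_k.$$

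**Lemma 10.** $[\chi_K'(P)\,\Xi\,(W+\langle a\rangle-Z)]_T=0$.

*Proof.* With $s_d=r_1+\dots+r_d$, direct computation and (4) give
$$(p_d-p_0)^2=2+A\big[(p_d-p_0)s_d\big]-(Y_d^*-Y_0^*)s_d,$$
$$(r_d-r_0)^2=\beta_0+\beta_{d-1}+\sum_{j=0}^{d-1}Y_j^*\big[\beta_j\,(r_d-r_0)\big].$$
Insert the translates of these identities in $W_k$. Replacing $\beta_{i+d-1}$ by $\beta_i$ costs $O(\ell^{-1/2})$, by summation by parts. By (18), the terms in $W_k+\langle a\rangle_k$ that involve neither $A$ nor $Y^*$ then add up to $\langle\zeta\rangle_k$.

By (3), $\zeta_i-v_i$ equals $O(1/n)$ plus $Y^*$ of a bounded field supported near $i$. Hence
$$W_k+\langle a\rangle_k-Z_k=AU_k+Y^*\mathbf b'_k+O(\ell^{-1/2}).\tag{20}$$
Here $\mathbf b'_{k,j}=O(\ell^{-1/2})m_j1_{j\in I_k}$, and $U_k=\langle u\rangle_k$ with
$$u_i=-\frac12\sum_{d\ge1}\psi(d)(p_{i+d}-p_i)(r_{i+1}+\dots+r_{i+d}).$$
On $\Omega_n$, (16) and the boundedness of $V''$ give
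$$U_k=O(\ell^{0.7}),\quad\Xi_k=O(\ell^{0.6}),\quad|\mathbf b'_k|+|YU_k|=O(\ell^{0.1}),\quad|Y\Xi_k|=O(1).$$

Multiply (20) by $\chi_K'(P_k)\Xi_k$. The last term is negligible because $\|\Xi\|=O(1)$. The multiplier commutes with $Y_j^*$ for $j\in I_k$, and $\ell^{-1}|\Xi_k||\mathbf b'_k|=O(\ell^{-0.3})$. So the divergence term is negligible by Lemma 7(i).

For the remaining term, let $F_k=\ell^{-1}\chi_K'(P_k)\Xi_kU_k$. Then $F_k=O(\ell^{0.3})$ and $|YF_k|=O(\ell^{-0.3})$. So $[\ell\mathcal AF]_T=0$ by Lemma 7(ii). Moreover,
$$\ell\mathcal AF=\chi_K'(P)\,\Xi\,AU+\chi_K''(P)\,(\mathcal AP)\,\Xi\,U+\chi_K'(P)\,U\,\mathcal A\Xi.$$
By (13), the middle term is $O(\ell^{-0.3})(1+\Xi^2)$, which is negligible. It remains to show that the last term is negligible.

We have $\mathcal A\xi_i=V''(r_i)\nabla\hat p_{i-1}+O(1/n)$. Put $\rho_i=q^-(i-k)$. Summation by parts and Lemma 3(ii) give
$$\mathcal A\Xi_k=-\sum_iY_i^*\big(\sqrt\ell\,\rho_i\,\hat p_i\,\beta_i^{V''}\big)-\sqrt\ell\sum_i\nabla\rho_i\,\hat p_i\,V''(r_{i+1})+O(\ell^{-3/2}).$$
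In the first sum, the vector field has length $O(\ell^{0.1})$ on $\Omega_n$, and the operators commute with $\chi_K'(P_k)U_k$. Lemma 7(i) then applies with a field of length $O(\ell^{-1+0.7+0.1})=o(1)$.

The variables $\hat p_iV''(r_{i+1})$ are independent, centred and sub-Gaussian under $\mu_t$. By (9), the second term has norm $\|\cdot\|=O(\ell^{-1})$. It and the third term remain negligible after multiplication by $U_k=O(\ell^{0.7})$. ∎

### 5.5 Conclusion

Lemmas 9 and 10 give
$$[\langle a\rangle\Xi]_t\le C_RKN^{-1/2}+[F]_t,\qquad F=(1-\chi_K'(P))\,\langle a\rangle\,\Xi+\chi_K'(P)\,\Xi\,Z.\tag{21}$$
Let $E_k=\{|P_k|>K\}\cup\{|Z_k|>N^{-1/4}\}$. Then
$$|F_k|\le N^{-1/4}|\Xi_k|+\big(\langle a\rangle_k^2+\Xi_k^2+Z_k^2\big)1_{E_k}.\tag{22}$$

We first estimate $Z$. For $L\in\{\ell_1,\ell_2\}$,
$$\sum_iq_L(k-i)v_i=\sum_l\Gamma_l\,\xi_l,\qquad\Gamma_l=\frac1N\sum_{d=2}^{N+1}q_L(k-l+d)\,\alpha_{l-d}.$$
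For large $n$, at most $3L$ terms are non-zero. Each $\Gamma_l$ is bounded by $C/L$ and depends only on sites to the left of $l$. Integrating out the sites from right to left shows that this sum is an $L$-average, with constants independent of $N$ and $R$.

Under $\mu_t$, the $\alpha_i$ have mean $O(1/n)$ and are independent at distance at least 2. Hence $\mu_t(\Gamma_l^2)\le C/(NL^2)$ for large $n$. The terms $\Gamma_l\xi_l$ are orthogonal, so $\mu_t(Z_k^2)\le CR/N$ and
$$\mu_t(|Z_k|>N^{-1/4})\le CRN^{-1/2}.$$
Apply (8) to the indicators of these events, with $\lambda=\frac12\log N$. Bound $\mathbf Q(|P_k|>K)$ by (9) and Chebyshev's inequality. For large $n$, uniformly in time,
$$\frac1n\sum_k\mathbf Q(E_k)\le C_R\Big(\frac1{K^2}+\frac1{\log N}\Big).\tag{23}$$

Each of $\langle a\rangle$, $\Xi$ and $Z$ is $\sqrt\ell$ times a sum or difference of an $\ell_1$-average and an $\ell_2$-average. Apply (9) to each average at its own scale $L$, using
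$$z^21_E\le(z^2-D/L)_++(D/L)1_E.$$
At time $s$ this gives
$$\frac1n\sum_k\mathbf E\big[(\langle a\rangle_k^2+\Xi_k^2+Z_k^2)1_{E_k}\big]\le C\frac{\mathcal H(s)}{\sqrt n}+CR\Big(e^{-D/C}+\frac Dn\sum_k\mathbf Q(E_k)\Big).\tag{24}$$
The constant in front of $\mathcal H(s)$ does not depend on $R,K,N,D$.

Combine (14) with (21)–(24). Since $\mathcal H(T)\le C\sqrt n$, Fatou's lemma gives
$$\limsup_n\frac{\mathcal B_t(g)}{\sqrt n}\le C\int_0^t\bar{\mathcal H}\,ds+\frac C{\sqrt R}+C_R\Big(e^{-D/C}+\frac D{K^2}+\frac D{\log N}+\frac K{N^{1/4}}\Big).$$
Let $N\to\infty$, then $K\to\infty$, then $D\to\infty$, and finally $R\to\infty$. We obtain
$$\limsup_nn^{-1/2}\mathcal B_t(g)\le C\int_0^t\bar{\mathcal H}\,ds.\tag{25}$$

Take $g$ to be a fixed multiple of $\partial_t\mathfrak r$. Then (10) gives $\bar{\mathcal H}(t)\le C\int_0^t\bar{\mathcal H}\,ds$. Since $\bar{\mathcal H}$ is bounded, it vanishes by Gronwall's lemma. Now (25) gives $\mathcal B_T(g)=o(\sqrt n)$ for every sequence $g$ bounded in $C^1$. This proves (b), and hence (a). ∎

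## 6. Proof of Theorem 1(c), and optimality

Now take $\mathbf Q=\mathbf P$. Let $\mathsf D_t(u,v)=(\partial_x(cv),\partial_xu)$, and define $\mathcal R_t$ by
$$\mathcal X^n_t=\mathcal X^n_0+\int_0^t\mathsf D_s\mathcal X^n_s\,ds+\mathcal R_t.$$
Let $h=(h_1,h_2)$ be smooth. The stochastic equations, (1) and summation by parts show that $\mathcal R_t(h)$ is the sum of three terms:

- the term $-n^{-1/2}\int_0^t\sum_ih_1'(i/n)\Phi_i\,ds$;
- a time integral whose integrand is at most $C\gamma n^{-3/2}\|h\|_{C^2}\sum_i(1+|\eta_i|)$ in absolute value;
- a martingale with quadratic variation at most $C\gamma n^{-1}\|h\|_{C^1}^2$.

By (b), (6) and $\gamma=o(\sqrt n)$, there is $\varepsilon_n\to0$, independent of $h$, with
$$\mathbf E\sup_t|\mathcal R_t(h)|\le\varepsilon_n\|h\|_{C^2}.$$
Summing over Fourier modes gives $\mathbf E\sup_t\|\mathcal R_t\|_{H^{1-\kappa}}\to0$ for $\kappa>4$.

The system (2) is symmetrized by $\operatorname{diag}(1,c)$. Its coefficient is smooth and bounded below, uniformly in $n$. By the standard energy estimate, $\mathsf U_{t,s}$ is uniformly bounded on every Sobolev space. Duhamel's formula gives
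$$\mathcal X^n_t-\mathsf U_{t,0}\mathcal X^n_0=\mathcal R_t+\int_0^t\mathsf U_{t,s}\mathsf D_s\mathcal R_s\,ds,$$
which proves the first claim of (c).

If $c$ converges uniformly, then by interpolation it converges in $C^\infty$. The propagators then converge strongly on $H^{-\kappa}$, uniformly in $t$. The convergence in law follows. ∎

**Optimality of the entropy condition.** Fix $V$, $\gamma$ and a constant state $\mathfrak u^0=(0,r_*)$ with $\boldsymbol\tau''(r_*)\ne0$. Let $\mathfrak u^\epsilon$ solve (1) with initial datum $(0,r_*+\epsilon\cos2\pi x)$, where $\epsilon=n^{-1/4}$. Start the chain from the corresponding local Gibbs measure. Its entropy relative to the Gibbs measure of $\mathfrak u^0$ is $O(\sqrt n)$.

By smooth dependence on the data,
$$\mathfrak u^\epsilon=\mathfrak u^0+\epsilon\mathfrak u^{(1)}+\epsilon^2\mathfrak u^{(2)}+O(\epsilon^3).$$
Here $\mathfrak u^{(1)}$ solves (2) around $\mathfrak u^0$. The term $\mathfrak u^{(2)}$ starts from zero and solves the same system with the non-zero source $\frac12\boldsymbol\tau''(r_*)\,\partial_x(\mathfrak r^{(1)})^2$ in the first equation.

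Theorem 1 applies to the profiles $\mathfrak u^\epsilon$. It shows that, with the field and propagator taken around $\mathfrak u^0$,
$$\mathcal X^n_t-\mathsf U_{t,0}\mathcal X^n_0\to\mathfrak u^{(2)}(t)$$
in probability. This limit is not identically zero, so (c) fails under the assumption $H_n(0)=O(\sqrt n)$.
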